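\documentclass[12pt,a4paper]{report}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\stmt}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\par\medskip\noindent\textit{Proof}.\ }

\begin{document}

\begin{center}
\LARGE\textbf{THE $p$-ADIC MONODROMY\\ OF HYPERSURFACES\\
AND COMPLETE INTERSECTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent AMS classification: 11G25, 14D05, 14F20, 14F30, 14G10, 14M10.

\medskip
\noindent Keywords: $p$-adic \'etale cohomology, unit roots, Hasse--Witt matrix,
monodromy, Igusa tower, hyperplane arrangements, reflection groups, zeta functions.

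\bigskip
\noindent\textbf{R\'esum\'e}

\medskip
Nous calculons le groupe de monodromie de la cohomologie \'etale $p$-adique des
hypersurfaces ordinaires en toute caract\'eristique $p>0$, et des intersections
compl\`etes ordinaires pour $p$ impair. C'est le groupe lin\'eaire tout entier sur
$\Z_p$, sauf pour $p=2$ et les hypersurfaces de degr\'e $d$ de $\PP^n$ avec $d-n$
impair, o\`u c'est le stabilisateur d'une classe explicite modulo $2$. La
r\'epartition des racines unit\'es des fonctions z\^eta en d\'ecoule.

\bigskip
\noindent\textbf{Abstract}

\medskip
Let $X$ be an ordinary complete intersection of dimension $m\geq1$ and geometric
genus $h$ in characteristic $p>0$. Then $H^m_{\text{\'et}}(X,\Z_p)$ is free of rank
$h$. For $p$ odd we prove that the monodromy group of the universal family on this
module is $\GL_h(\Z_p)$, in every dimension and multidegree. For $p=2$ and
hypersurfaces of degree $d$ in $\PP^n$, the group is $\GL_h(\Z_2)$ when $d-n$ is
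even. When $d-n$ is odd, it is the stabilizer of an explicit class modulo $2$, of
index $2^h-1$. This settles the analogue of Igusa's theorem for all hypersurfaces.
Complete intersections of codimension at least $2$ in characteristic $2$ are not
settled here.

As applications we obtain the limiting distribution of the unit-root factors of zeta
functions, and of the $p$-parts of class groups of plane curves.

\bigskip
\noindent\textbf{Contents}

\begin{enumerate}
\item[0.] Introduction
\item[I.] The unit-root sheaf\\
0. Notations. 1. The Hasse--Witt locus. 2. An invariant in characteristic $2$.
\item[II.] Hyperplane arrangements and monodromy\\
1. Reducible complete intersections. 2. Reflections. 3. The determinant.
\item[III.] The reflection group\\
1. Transvections. 2. Case of odd characteristic. 3. Case of hypersurfaces.
\item[IV.] Monodromy groups and zeta functions\\
1. The monodromy theorem. 2. Unit roots and class groups.
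\item[] Bibliography
\end{enumerate}

\chapter*{0. Introduction}

\section*{0.1. The unit-root sheaf}

Chapter I sets up the problem. Consider the universal family of complete
intersections of dimension $m$ and given multidegree in $\PP^n$, in characteristic
$p$. Where the Hasse--Witt matrix is invertible, the groups $H^m(X,\Z_p)$ form a
lisse sheaf of rank $h=\dim H^m(X,\cO_X)$ [prop (1.1)]. This locus is not empty, by
Koblitz [Ko] and Illusie [Il 2]. Over a finite field the sheaf carries the $p$-adic
unit roots of the zeta function. The problem is to find its monodromy group
$G\subset\GL_h(\Z_p)$.

In \S2 we exhibit a constraint on $G$. For $p=2$ and hypersurfaces of degree $d$ with
$d-n$ odd, $G$ fixes a nonzero class $\theta$ modulo $2$ [prop (2.1)]. For plane curves
of odd degree this phenomenon was found, in terms of theta characteristics, by Cais,
Ellenberg and Zureick-Brown [C-E-Z].

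\section*{0.2. Hyperplane arrangements and monodromy}

In Chapter II the base point is a complete intersection whose equations are products
of general linear forms. The sheaf is still lisse there, and its dual stalk is the
module of $m$-cycles of a product of simplices [prop (1.3)]. Deforming two of the
hyperplanes into a quadric produces explicit reflections in $G$ [theo (2.1)]. A
deformation in which curves of genus one appear shows that $\det G=\Z_p^\times$
[theo (3.1)].

The use of reducible fibres to compute $p$-adic monodromy goes back, for curves, to
Ekedahl [Ek]; see also Achter and Pries [A-P 1]. The computation of the determinant
rests on Igusa's local theorem [Ig].

\section*{0.3. The reflection group}

Chapter III is linear algebra. Several of the reflections share the same root, so
their products are transvections. For $p$ odd, a theorem of McLaughlin [McL] then shows
that they generate a group whose closure contains $\SL_h(\Z_p)$ [theo (2.2)]. For
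hypersurfaces a direct argument covers every $p$, and shows that $\theta$ is the only
constraint [theo (3.2)].

\section*{0.4. Monodromy groups and zeta functions}

The main result is [IV, theo (1.1)]. For $p$ odd, $G=\GL_h(\Z_p)$ for all complete
intersections. For $p=2$ and hypersurfaces, $G$ is $\GL_h(\Z_2)$ if $d-n$ is even and
the stabilizer of $\theta$ if $d-n$ is odd. Equidistribution of unit roots and of the
$p$-parts of class groups follows [cor (2.1), (2.2)].

The corresponding questions away from $p$ were answered by Deligne, who found the
Zariski closure of the $\ell$-adic monodromy [De, 4.4], and by Beauville, who found the
integral monodromy over $\mathbb C$ [Be]. At $p$, surjectivity is due to Igusa for
elliptic curves [Ig], to Faltings and Chai for principally polarized abelian varieties
[F-C], and to Ekedahl for the general curve of genus $g$ [Ek]. Achter and Pries treated
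$p$-rank strata and, for $p$ odd, hyperelliptic curves [A-P 1], [A-P 2]. D'Addezio's
proof of the parabolicity conjecture [D'A] controls the Zariski closure of unit-root
monodromy in general, but not the group itself. For complete intersections with
$h\geq2$, the only cases of $G$ that we know in the literature are the canonical curves
of genus $3$, $4$ and $5$, which are covered by [Ek].

\chapter*{I. The unit-root sheaf}

\section*{0. Notations}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Cohomology
with coefficients in $\Z/p^s$ or $\Z_p$ is \'etale cohomology. We fix integers
$n>r\geq1$ and $d_1,\dots,d_r\geq2$, and put
$$m=n-r,\qquad d=d_1+\dots+d_r.$$

Let $E$ be the affine space of tuples $f=(f_1,\dots,f_r)$ of forms of degrees
$d_1,\dots,d_r$ in $x_0,\dots,x_n$. Let $E^\circ\subset E$ be the open set where
$X_f=V(f_1,\dots,f_r)\subset\PP^n$ has dimension $m$, and let
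$\pi:\mathcal X\to E^\circ$ be the universal family. It is flat and projective.

By the Koszul complex, $H^0(X_f,\cO)=k$ and $H^j(X_f,\cO)=0$ for $j\neq0,m$. The
dimension $h$ of $H^m(X_f,\cO)$ is constant, and it is nonzero exactly when
$d\geq n+1$. The sheaves $R^j\pi_*\cO$ are therefore locally free and commute with base
change. \emph{We assume $d\geq n+1$.} For $r=1$ one has $h=\binom{d-1}{n}$.

Let $S\subset E^\circ$ be the open set where the Frobenius $F$ of $H^m(X_f,\cO)$ is
bijective. The fibres over $S$ are allowed to be singular.

\section*{1. The Hasse--Witt locus}

For a proper scheme $Y$ over an algebraically closed field of characteristic $p$, the
Artin--Schreier sequence gives
$$H^j(Y,\F_p)=H^j(Y,\cO_Y)^{F=1},\leqno(1.0)$$
and the $\F_p$-dimension of this space is the stable rank of $F$ [K 1].

We call $Y$ \emph{acyclic} if, for all $s$, $H^0(Y,\Z/p^s)=\Z/p^s$ and the higher
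groups vanish. By (1.0), a linear space is acyclic. So is any complete intersection of
positive dimension in $\PP^N$ whose degrees have sum at most $N$.

\stmt{Proposition (1.1).}
\textit{On $S$, the sheaf $\mathcal F_s=R^m\pi_*(\Z/p^s)$ is locally constant and free
of rank $h$ over $\Z/p^s$. The $\mathcal F_s$ form a lisse $\Z_p$-sheaf.}

\pf
The sheaf $R^{m-1}\pi_*\cO$ is $0$ or $\cO_S$, so $F-1$ is surjective on it for the
\'etale topology. Hence $\mathcal F_1$ is the kernel of $F-1$ on $R^m\pi_*\cO$. Locally
this kernel is defined by $\xi=A\xi^{(p)}$ with $A$ invertible, so it is finite \'etale
of degree $p^h$.

By (1.0), the geometric fibres are connected and have $\F_p$-cohomology only in degrees
$0$ and $m$. Proper base change gives exact sequences
$$0\to\mathcal F_1\to\mathcal F_{s+1}\to\mathcal F_s\to0$$
and isomorphisms $\mathcal F_s/p\simeq\mathcal F_1$. Thus $\mathcal F_s$ is locally
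constant, and its stalks have order $p^{sh}$ and $h$ generators. $\square$

\stmt{Definition (1.2).}
\textit{For $f\in S(k)$ put $\Lambda_f=\Hom(H^m(X_f,\Z_p),\Z_p)$. The monodromy group
$G$ is the image of $\pi_1(S,f)$ in $\GL(\Lambda_f)$.}

\medskip
The group $G$ is closed. Since $S$ is normal and irreducible, $G$ does not change if $S$
is replaced by a nonempty open subset, such as the locus of smooth ordinary complete
intersections.

\section*{2. An invariant in characteristic $2$}

\stmt{Proposition (2.1).}
\textit{Suppose $p=2$, $r=1$ and $d-n$ odd. Then $G$ fixes a nonzero element $\theta$
of $\Lambda_f/2\Lambda_f$.}

\pf
Write $f=\sum a_vx^v$, with $a_v=0$ if $v\notin\mathbb N^{n+1}$. Identify
$H^{n-1}(X_f,\cO)$ with $H^n(\PP^n,\cO(-d))$. Its elements are the sums
$\xi=\sum\xi_ux^{-u}$, where $|u|=d$ and all $u_i>0$. Frobenius becomes
$\xi\mapsto f\xi^2$, that is,
$$(F\xi)_v=\sum_u a_{2u-v}\,\xi_u^2 .$$

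Call $v$ \emph{odd} if all its coordinates are odd. There are odd
$v\in\mathbb N^{n+1}$ with $|v|=d$, because $d-n-1$ is even and nonnegative. Put
$$\theta(\xi)=\sum_{v\ \mathrm{odd}}a_v\,\xi_v .\leqno(2.1.1)$$
The involution $v\mapsto2u-v$ preserves oddness, and its only fixed point is $v=u$. The
other terms cancel in pairs, so
$$\theta(F\xi)=\sum_u\xi_u^2\sum_{v\ \mathrm{odd}}a_va_{2u-v}
=\sum_{u\ \mathrm{odd}}a_u^2\xi_u^2=\theta(\xi)^2 .$$

Therefore $\theta$ induces a morphism of sheaves $\mathcal F_1\to\F_2$ on $S$. For
$f\in S$ the vectors fixed by $F$ span $H^{n-1}(X_f,\cO)$, so this morphism is nonzero
at a general point. As $S$ is connected, it is nonzero everywhere. $\square$

\chapter*{II. Hyperplane arrangements and monodromy}

\section*{1. Reducible complete intersections}

\textbf{1.1.} Suppose given factorizations $f_i=\prod_{b\in B_i}g_b$. We call the $B_i$
\emph{blocks}, and write $B$ for their disjoint union. A subset $J\subset B$ is
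\emph{admissible} if it meets every block. In that case
$X_J=\bigcap_{b\in J}V(g_b)$ is contained in $X_f$.

Let $R=\Z/p^s$ and put
$$\mathcal K^t=\bigoplus_{J\ \mathrm{admissible},\ |J|=t}R_{X_J},$$
with the alternating \v Cech differential. This complex is the tensor product of the
Mayer--Vietoris resolutions of the sheaves $R_{V(f_i)}$, each placed in degrees
$\geq1$. All the stalks involved are free over $R$, so
$$0\to R_{X_f}\to\mathcal K^r\to\mathcal K^{r+1}\to\cdots\leqno(1.1.1)$$
is exact. The same holds in families. We obtain a spectral sequence
$$E_1^{t,j}=\bigoplus_{|J|=t}H^j(X_J,R)\ \Longrightarrow\ H^{t+j-r}(X_f,R).
\leqno(1.1.2)$$
Here and below, $J$ runs over admissible subsets.

Suppose that $X_J$ is acyclic for $|J|<n$, finite for $|J|=n$, and empty for $|J|>n$.
Then only the row $j=0$ is nonzero, and
$$H^m(X_f,R)=\mathrm{Coker}\Big(\bigoplus_{|J|=n-1}R\longrightarrow
\bigoplus_{|J|=n}H^0(X_J,R)\Big).\leqno(1.1.3)$$

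\medskip
\noindent\textbf{1.2.} Now take $|B_i|=d_i$, and fix linear forms $(\ell_b)_{b\in B}$
of which any $n+1$ are independent. For any $J\subset B$, let $H_J$ be the linear space
defined by the $\ell_b$ with $b\in J$. Our base point is
$$f^0=\Big(\prod_{b\in B_i}\ell_b\Big)_{1\leq i\leq r}\in E^\circ .$$

Give the exterior algebra of $\Z_p^B$ the differential $\partial$ with $\partial e_b=1$.
Let $C_\bullet$ be its quotient by the span of the $e_J$ with $J$ not admissible. Up to
a shift by $r$, this is the cellular chain complex of the polytope
$$P=\Delta^{d_1-1}\times\dots\times\Delta^{d_r-1}.$$
Its homology is $\Z_p$, in degree $r$. Put
$$\Lambda=\mathrm{Ker}(\partial:C_n\to C_{n-1})=\partial C_{n+1}.$$

The complex $C_\bullet$ is split. So for any $\Z_p$-module $A$, the module
$\Lambda\otimes A$ consists of the cycles with coefficients in $A$. These are the
alternating functions $c:B^n\to A$ that vanish on non-admissible tuples and satisfy
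$$\sum_{x\in B}c(x,K)=0\quad\text{for every admissible $(n-1)$-tuple $K$}.
\leqno(1.2.1)$$

An admissible subset $T$ with $n+1$ elements will be called a \emph{cell}. Its
\emph{facets} are its admissible subsets $T\setminus\{i\}$. Two distinct cells have at
most one facet in common; if they have one, they are \emph{adjacent}. Order each cell and
put $z_T=\partial e_T$. The $z_T$ span $\Lambda$.

For a facet $T\setminus\{i\}$, let $\varphi_{T,i}:\Lambda\to\Z_p$ be the coefficient
on that facet, with the sign chosen so that $\varphi_{T,i}(z_T)=1$. For every cell $T'$,
$$\varphi_{T,i}(z_{T'})=\pm1\ \text{ if }\ T\setminus\{i\}\subset T',\qquad
\varphi_{T,i}(z_{T'})=0\ \text{ otherwise}.\leqno(1.2.2)$$

A \emph{pair} is a set of two elements of the same block. If $\{i,j\}\subset T$ is a
pair, then $T\setminus\{i\}$ and $T\setminus\{j\}$ are facets, and we put
$$\alpha_{T;i,j}=\varphi_{T,i}+\varphi_{T,j},\qquad
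\sigma_{T;i,j}(c)=c-\alpha_{T;i,j}(c)\,z_T .\leqno(1.2.3)$$
This is a reflection of $\Lambda$. It sends $z_T$ to $-z_T$ and has determinant $-1$.

\stmt{Proposition (1.3).}
\textit{The point $f^0$ lies in $S$, and \textup{(1.1.3)} identifies $\Lambda_{f^0}$
with $\Lambda$.}

\pf
By (1.1.2), $\chi(X_{f^0},\F_p)=\sum_{|J|\leq n}(-1)^{|J|-r}$.

Let $y\in K_0(\PP^n)$ be the class of the structure sheaf of a hyperplane. The class of
$\cO_{X_{f^0}}$ is
$$\prod_i\big(1-(1-y)^{d_i}\big)=\sum_J(-1)^{|J|-r}y^{|J|}.$$
Since $\chi(y^t)$ is $1$ for $t\leq n$ and $0$ for $t>n$, we get
$\chi(X_{f^0},\cO)=\chi(X_{f^0},\F_p)$. Hence $\dim H^m(X_{f^0},\F_p)=h$, and
$f^0\in S$ by [I, (1.0)]. The second assertion follows by dualizing (1.1.3). $\square$

\medskip
From now on we regard $G$ as a subgroup of $\GL(\Lambda)$.

\section*{2. Reflections}

\stmt{Theorem (2.1).}
\textit{For every cell $T$ and every pair $\{i,j\}\subset T$, the reflection
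$\sigma_{T;i,j}$ belongs to $G$.}

\pf
Put $K=T\setminus\{i,j\}$. We proceed in three steps.

\medskip
\noindent\textbf{Step 1: a family of quadrics.}
For a quadratic form $Q$, let $f^Q$ be obtained from $f^0$ by replacing the factor
$Q_0=\ell_i\ell_j$ by $Q$. The factors of $f^Q$ are indexed by the set $B'$ obtained from
$B$ by merging $i$ and $j$ into one element $*$.

Let $\Omega$ be the open set of forms $Q$ such that $f^Q\in S$ and, for every
$J\subset B\setminus\{i,j\}$:
\begin{itemize}
\item[(i)] if $|J|=n$, then $Q$ does not vanish at the point $H_J$;
\item[(ii)] if $|J|=n-1$, then $Q$ has exactly two distinct zeros on the line $H_J$.
\end{itemize}
It contains $Q_0$. For $J$ as in (ii), the zeros of $Q$ on $H_J$ form an \'etale double
cover $Z_J\to\Omega$.

Since $d-2\geq n-1$, every $H_J$ with $J\subset B\setminus\{i,j\}$ and $|J|\leq n-1$
contains one of the lines in (ii). So for $Q\in\Omega$, the strata of $X_{f^Q}$ indexed
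by fewer than $n$ elements of $B'$ are linear spaces or quadrics of positive dimension.
They are acyclic, and (1.1.3) applies over $\Omega$. Consequently $\pi_1(\Omega,Q_0)$
acts on the cohomology by permuting the points of the fibres of the covers $Z_J$.

\medskip
\noindent\textbf{Step 2: a loop that exchanges the sheets of $Z_K$ only.}
The lines in (ii) are distinct. Choose a point $x\in H_K$ that lies on none of the
others. Consider the vector space of quadratic forms whose restriction to $H_K$ vanishes
to order at least $2$ at $x$. It contains every product of two linear forms vanishing
at $x$. Hence its general member $Q_1$ is nonzero on $H_K$, and has two distinct zeros on
each of the other lines.

Let $A$ be the henselization at $Q_1$ of the space of all quadratic forms, and let $L$ be
its fraction field. For $J\neq K$ the cover $Z_J$ extends to an \'etale cover of
$\mathrm{Spec}\,A$, so it splits over $L$.

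The variety $\{(Q,y):y\in H_K,\ Q(y)=0\}$ is a vector bundle over $H_K$, so it is smooth.
It is finite over a neighbourhood of $Q_1$ and has a single point above $Q_1$. Its base
change to $A$ is thus the spectrum of a regular local ring, which is a domain. So $Z_K$
is connected over $L$.

It follows that some $\gamma\in\pi_1(\Omega,Q_0)$ exchanges the two sheets of $Z_K$ and
acts trivially on the other $Z_J$.

\medskip
\noindent\textbf{Step 3: the action of $\gamma$ on $\Lambda$.}
On $X_{f^0}$ there are two resolutions (1.1.1), indexed by $B'$ and by $B$. Pulling back
alternating cochains along $B\to B'$, and restricting them to the smaller strata, gives a
morphism from the first to the second. It is compatible with the augmentations.

The dual map on cycles is therefore an isomorphism. It forgets the coefficients of $c$ on
the subsets that contain both $i$ and $j$, and keeps all the others. In particular,
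$c(i,K)$ and $c(j,K)$ become the coefficients of the two points of the stratum indexed by
$(*,K)$.

Thus $\gamma c$ is the unique cycle which, on the subsets not containing $\{i,j\}$, is
obtained from $c$ by exchanging $c(i,K)$ and $c(j,K)$. Order $T$ as $(i,j,K)$. Then
$$z_T=e_j\wedge e_K-e_i\wedge e_K+e_i\wedge e_j\wedge\partial e_K ,$$
and so
$$\gamma c=c+\big(c(i,K)-c(j,K)\big)z_T .$$
Since $\varphi_{T,i}(c)=c(j,K)$ and $\varphi_{T,j}(c)=-c(i,K)$, this is
$\sigma_{T;i,j}(c)$. $\square$

\section*{3. The determinant}

We use Igusa's theorem in the following form [Ig], [K 2, 4.3].

\medskip
\noindent(3.0) \textit{Let $C/k[[t]]$ be the universal deformation in characteristic $p$
of a supersingular elliptic curve. The character by which the absolute Galois group of
$k((t))$ acts on $H^1(C_{\bar\eta},\Z_p)$ has image $\Z_p^\times$.}

\stmt{Theorem (3.1).} \textit{One has $\det G=\Z_p^\times$.}

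\pf
By (2.1), $-1\in\det G$. It is therefore enough to prove surjectivity modulo $\pm1$.

\medskip
\noindent\textbf{Step 1: curves of genus one.}
If some $d_i\geq3$, replace the product of three linear factors of $f^0_i$ by a variable
cubic form, and put $N=2$. Otherwise $2r=d\geq r+2$, so $r\geq2$. In that case replace
$f^0_1$ and $f^0_2$ by variable quadratic forms, and put $N=3$. Let $W$ be the vector
space of these cubic forms, or of these pairs of quadratic forms.

For general $g\in W$, the resulting complete intersection $X^g$ lies over $S$, by (1.3),
and its strata have the expected dimension. The strata of positive dimension are acyclic,
except for the curves $C_K$ of arithmetic genus one that $g$ cuts out on the spaces
$H_K\simeq\PP^N$. Here $K$ runs over the sets of $n-N$ remaining linear factors that meet
every unmodified block. Such sets exist: there are $d-N-1\geq n-N$ remaining factors, and
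$r-N+1\leq n-N$ unmodified blocks.

Let $\chi_K$ be the character of monodromy on $H^1(C_K,\Z_p)$. Pass to the limit in
(1.1.2), tensor with $\Q_p$, and take determinants. The terms $H^0$ are permutation
representations, so
$$\det H^m(X^g,\Q_p)=\pm\prod_K\chi_K .\leqno(3.1.1)$$

\medskip
\noindent\textbf{Step 2: one curve can be made supersingular on its own.}
Restriction to $H_K$ gives a linear surjection $W\to W_K$ onto the space of equations of
plane cubics, or of intersections of two quadrics in $\PP^3$. Let $S_K\subset W_K$ be the
open set defined as in [I, \S0].

Every elliptic curve occurs in the family over $W_K$. The family is versal at each smooth
member $C$. Indeed $W_K$ surjects onto the sections of the normal bundle, and
$H^1(C,T_{\PP^N}|_C)=0$ by the Euler sequence.

Fix $K$. Let $D\subset W_K$ be the closure of an irreducible component of the locus of
smooth supersingular curves. It is a hypersurface, stable under the connected group
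$\GL_{N+1}$. Let $\widetilde D$ be its inverse image in $W$.

We claim that for $K'\neq K$ a general point of $\widetilde D$ maps into $S_{K'}$.
Suppose not. Then $\widetilde D$ is an irreducible component of the inverse image of
$W_{K'}\setminus S_{K'}$, so it is stable under translation by
$\mathrm{Ker}(W\to W_{K'})$. Choose a linear form $\ell$ that vanishes on $H_{K'}$ but
not on $H_K$. Then $D$ is stable under translation by all the multiples of $\ell$ in
$W_K$. By $\GL_{N+1}$-invariance the same holds for every linear form on $H_K$. These
multiples span $W_K$, so $D=W_K$, a contradiction.

\medskip
\noindent\textbf{Step 3: conclusion.}
Let $g_1$ be a general point of $\widetilde D$. By versality there is an arc
$\mathrm{Spec}\,k[[t]]\to W$ through $g_1$ along which $C_K$ is the universal deformation
of its special fibre. This condition depends only on the tangent vector of the arc. We may
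therefore also assume that the generic point of the arc is general in the sense of Step 1.

On the Galois group of $k((t))$, the character $\chi_K$ is surjective by (3.0). The other
$\chi_{K'}$ are trivial, by Step 2 and [I, (1.1)]. Now apply (3.1.1). $\square$

\chapter*{III. The reflection group}

We keep the notations of [II, 1.2]. Let $\Gamma\subset\GL(\Lambda)$ be the closure of the
group generated by the $\sigma_{T;i,j}$. By [II, (2.1)], $\Gamma\subset G$.

\section*{1. Transvections}

For $z\in\Lambda$ and a linear form $\varphi$ with $\varphi(z)=0$, we write
$1+z\otimes\varphi$ for the transvection $c\mapsto c+\varphi(c)z$. For a cell $T$, put
$$M_T=\{\varphi\in\Hom(\Lambda,\Z_p):\ \varphi(z_T)=0,\ \
1+z_T\otimes\varphi\in\Gamma\}.$$
This is a closed subgroup of $\Hom(\Lambda,\Z_p)$, and hence a $\Z_p$-submodule.

\stmt{Lemma (1.1).}
\begin{enumerate}
\item[(1)] \textit{If $\{i,j\}$ and $\{a,b\}$ are pairs in $T$, then
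$\alpha_{T;i,j}-\alpha_{T;a,b}\in M_T$.}
\item[(2)] \textit{If $T'$ is adjacent to $T$, there is $\varphi\in M_T$ with
$\varphi(z_{T'})=\pm1$.}
\item[(3)] \textit{Let $T'$ be a cell such that $\varphi(z_{T'})$ is a unit for some
$\varphi\in M_T$. Let $\{a,b\}\subset T'$ be a pair such that neither
$T'\setminus\{a\}$ nor $T'\setminus\{b\}$ is contained in $T$. Then
$\alpha_{T';a,b}\in M_T$.}
\end{enumerate}

\pf
\textit{For (1)}, one has
$\sigma_{T;a,b}\,\sigma_{T;i,j}=1+z_T\otimes(\alpha_{T;i,j}-\alpha_{T;a,b})$.

\textit{For (2)}, let $T\setminus\{i\}$ be the common facet. Being admissible, it
contains an element $j$ of the block of $i$. Since $n>r$, it also contains a pair
$\{a,b\}$. By [II, (1.2.2)], the form in (1) takes the value $\pm1$ on $z_{T'}$.

\textit{For (3)}, the reflection $\sigma=\sigma_{T';a,b}$ fixes $z_T$. Conjugation by
$\sigma$ shows that $M_T$ contains
$\varphi\circ\sigma=\varphi-\varphi(z_{T'})\,\alpha_{T';a,b}$. $\square$

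\section*{2. Case of odd characteristic}

In this section $p$ is odd and $V=\Lambda/p\Lambda$.

\stmt{Proposition (2.1).} \textit{The $\Gamma$-module $V$ is irreducible.}

\pf
We first show that a cycle $c\in V$ killed by all the $\alpha_{T;i,j}$ is zero. For such
a cycle, $c(i,K)=c(j,K)$ whenever $\{i,j\}$ is a pair disjoint from $K$.

An admissible $n$-subset $J$ contains a pair, so write $J=(a,b,K_0)$ with $\{a,b\}$ a
pair. Both $(b,K_0)$ and $(a,K_0)$ are admissible, and [II, (1.2.1)] gives
$$c(a,b,K_0)+\sum_{x\notin J}c(x,b,K_0)=0,\qquad
c(b,a,K_0)+\sum_{x\notin J}c(x,a,K_0)=0 .$$
The two sums agree term by term. Subtracting gives $2c(J)=0$, so $c=0$.

Now let $V'$ be a nonzero submodule and $0\neq c\in V'$. Some $\alpha_{T;i,j}(c)$ is
nonzero, so $z_T\in V'$. Let $T'$ be adjacent to $T$, with common facet
$T'\setminus\{x\}$, and choose a pair $\{x,b\}\subset T'$. Then
$\alpha_{T';x,b}(z_T)=\pm1$, so $z_{T'}\in V'$.

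The cells are the $(m+1)$-dimensional faces of the polytope $P$. Any two of them are
joined by a chain in which consecutive faces share an $m$-dimensional face. So $V'$
contains every $z_T$, and $V'=V$. $\square$

\medskip
We use McLaughlin's theorem [McL] in the following form: \textit{for $p$ odd, an
irreducible subgroup of $\SL_h(\F_p)$, $h\geq2$, generated by transvections is either
$\SL_h(\F_p)$ or the symplectic group of a nondegenerate alternating form.}

\stmt{Theorem (2.2).} \textit{For $p$ odd, $\Gamma$ contains $\SL(\Lambda)$.}

\pf
We may assume $h\geq2$, so that there are two adjacent cells. By (1.1)(2), $\Gamma$
contains a transvection $\tau=1+\nu$ whose reduction $\bar\tau$ modulo $p$ is nontrivial.
Let $\Gamma_1\subset\SL(\Lambda)$ be the closed subgroup generated by the
$\Gamma$-conjugates of $\tau$, and let $N$ be its image in $\SL(V)$.

\medskip
\textit{The group $N$ is irreducible.} By (2.1) and Clifford's theorem, $V$ is a direct
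sum of irreducible $N$-modules of equal dimension. This dimension is at least $2$, since
$\bar\tau$ has order $p$. As $\bar\tau-1$ has rank one, $\bar\tau$ is nontrivial on
exactly one summand $V_1$. So $V_1$ is an isotypic component.

Each generating reflection $\sigma$ permutes the isotypic components. It also fixes a
hyperplane pointwise, so $\sigma V_1\cap V_1\neq0$. Thus $V_1$ is stable under $\Gamma$,
and $V_1=V$.

\medskip
\textit{One has $N=\SL(V)$.} Otherwise, by McLaughlin's theorem, $N$ is a symplectic
group and $h\geq4$. A reflection $\sigma$ normalizes $N$, so it is a symplectic
similitude. It fixes pointwise a hyperplane on which the form is nonzero, so its
multiplier is $1$. Then $\det\sigma=1$ in $\F_p$, a contradiction.

\medskip
\textit{Lifting to $\Z_p$.} For every $s\geq1$, the group $\Gamma_1$ contains
$\tau^{p^s}=1+p^s\nu$. The $\SL(V)$-conjugates of a nilpotent endomorphism of rank one
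span the endomorphisms of trace zero. So $\Gamma_1$ fills each successive quotient of the
congruence filtration of $\SL(\Lambda)$. Being closed, it equals $\SL(\Lambda)$.
$\square$

\section*{3. Case of hypersurfaces}

In this section $r=1$, $d\geq n+2$, and $p$ is arbitrary. Every nonempty subset of $B$ is
admissible, and any two elements form a pair.

We say that we are in the \emph{exceptional case} if $p=2$ and $d-n$ is odd. In that case
the chain $\one$ with coefficient $1$ on every $n$-subset is a cycle modulo $2$, because
each $(n-1)$-subset lies in $d-n+1$ of them. So $\one\in\Lambda/2\Lambda$.

\stmt{Proposition (3.1).}
\textit{Let $T$ be a cell and $\varphi$ a linear form on $\Lambda$ with $\varphi(z_T)=0$.
In the exceptional case, assume also that $\varphi(\one)=0$ in $\F_2$. Then
$\varphi\in M_T$.}

\pf
\textbf{Step 1.} We show that for every cell $T''\neq T$, some element of $M_T$ takes a
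unit value on $z_{T''}$. We use induction on $\delta=|T''\setminus T|$. The case
$\delta=1$ is (1.1)(2).

If $\delta\geq2$, choose $y\in T''\setminus T$ and $a\in T\setminus T''$. The induction
hypothesis applies to $T'=(T''\setminus\{y\})\cup\{a\}$. The facet $T'\setminus\{a\}$ is
not contained in $T$. At most one of the $n+1\geq3$ facets of $T'$ is contained in $T$, so
there is $b\neq a$ with $T'\setminus\{b\}\not\subset T$. By (1.1)(3),
$\alpha_{T';a,b}\in M_T$. This form takes the value $\pm1$ on $z_{T''}$.

By (1.1)(1) and (1.1)(3), it follows that $M_T$ contains:
\begin{itemize}
\item[(i)] all the differences $\varphi_{T,i}-\varphi_{T,j}$;
\item[(ii)] all the $\alpha_{T';a,b}$ such that neither $T'\setminus\{a\}$ nor
$T'\setminus\{b\}$ lies in $T$.
\end{itemize}

\noindent\textbf{Step 2.} We bound the annihilator of $M_T$ in
$\Lambda\otimes\Q_p/\Z_p$. Let $c$ belong to it. By (i), after subtracting a multiple of
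$z_T$ we may assume that $c$ vanishes on the facets of $T$.

By (ii), $c(J)=\pm c(J')$ whenever $J,J'\not\subset T$ differ by one element. Such moves
connect all the $n$-subsets not contained in $T$. Indeed, one first reaches a set
$K\cup\{x\}$ with $K\subset T$, and one can then change $x$ and $K$ at will. So there is
$\varepsilon\in\Q_p/\Z_p$ with $c(J)=\pm\varepsilon$ for all $J\not\subset T$.

For an $(n-1)$-subset $K\subset T$, the cycle condition reads
$$\sum_{x\notin T}c(x,K)=0 .\leqno(3.1.1)$$
If $d=n+2$, this sum has one term, and $\varepsilon=0$.

If $d\geq n+3$, choose a cell $T'$ with two elements outside $T$. By (ii), any two of the
numbers $\varphi_{T',a}(c)$ have sum zero. There are at least three of them, so
$2\varepsilon=0$. Then (3.1.1) gives $(d-n-1)\varepsilon=0$.

Hence $c=0$, except that $c=\frac12(\one-z_T)$ is also possible in the exceptional case.
The annihilator of $M_T$ is therefore killed by $\varphi$. By Pontryagin duality,
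$\varphi\in M_T$. $\square$

\stmt{Theorem (3.2).}
\begin{enumerate}
\item[(1)] \textit{Outside the exceptional case, $\Gamma$ contains $\SL(\Lambda)$.}
\item[(2)] \textit{In the exceptional case, $\Gamma$ contains the stabilizer of
$\one\in\Lambda/2\Lambda$ in $\SL(\Lambda)$.}
\end{enumerate}

\pf
Fix $b_0\in B$. A cycle is determined by its coefficients on the $n$-subsets that avoid
$b_0$, and these can be prescribed freely. So the $z_T$ with $b_0\in T$ form a basis
$z_1,\dots,z_h$ of $\Lambda$.

\textit{For (1)}, proposition (3.1) shows that $\Gamma$ contains all the elementary
matrices in this basis.

\textit{For (2)}, we have $d\geq n+3$, so $h\geq6$. The vector $w=z_1+\dots+z_h$ reduces
to $\one$. Use the basis
$$v_1=z_1,\ \dots,\ v_{h-1}=z_{h-1},\ v_h=w,$$
and write $E_{ab}(t)=1+t\,v_a\otimes v_b^*$. By (3.1), $\Gamma$ contains $E_{ab}(\Z_2)$
for distinct $a,b<h$, and $E_{ah}(2\Z_2)$ for $a<h$. In particular it contains the copy
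of $\SL_{h-1}(\Z_2)$ that acts on $v_1,\dots,v_{h-1}$ and fixes $w$.

Put $y=v_1+\dots+v_{h-1}$ and $\varphi=v_1^*-v_2^*$. Then $\varphi$ kills $y$, $w$ and
$z_h=w-y$. The transvection $1+z_h\otimes\varphi$ lies in $\Gamma$ by (3.1), and
$1+y\otimes\varphi$ lies in $\SL_{h-1}(\Z_2)$. Their product is $1+w\otimes\varphi$.
Conjugating it by $\SL_{h-1}(\Z_2)$, we find that $\Gamma$ contains all the
$E_{hb}(\Z_2)$. Hence $\Gamma$ contains the stabilizer of $w$ in $\SL(\Lambda)$.

It remains to see that $\Gamma\cap\SL(\Lambda)$ moves $w$ to any vector of $w+2\Lambda$.
For $u\in1+2\Z_2$,
$$E_{h1}(1)\,E_{1h}(u-1)\,w=u\,w+(u-1)\,v_1 .$$
The matrices $E_{ah}(2\Z_2)$ then give the first $h-1$ coordinates arbitrary even values.
$\square$

\chapter*{IV. Monodromy groups and zeta functions}

\section*{1. The monodromy theorem}

\stmt{Theorem (1.1).}
\textit{Let $k$ be algebraically closed of characteristic $p>0$. Let $n>r\geq1$, and let
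$d_1,\dots,d_r\geq2$ have sum $d\geq n+1$. Let $G\subset\GL_h(\Z_p)$ be the monodromy
group, in the sense of \textup{[I, (1.2)]}, of the universal family of ordinary complete
intersections of multidegree $(d_1,\dots,d_r)$ in $\PP^n$.}
\begin{enumerate}
\item[(1)] \textit{If $p$ is odd, then $G=\GL_h(\Z_p)$.}
\item[(2)] \textit{If $p=2$, $r=1$ and $d-n$ is even, then $G=\GL_h(\Z_2)$.}
\item[(3)] \textit{If $p=2$, $r=1$ and $d-n$ is odd, then $G$ consists of all the
elements whose reduction modulo $2$ fixes the class $\theta$ of \textup{[I, (2.1)]}. Its
index in $\GL_h(\Z_2)$ is $2^h-1$.}
\end{enumerate}

\pf
By [II, (3.1)], $\det G=\Z_p^\times$. This settles the case $h=1$. Since
$\Gamma\subset G$, assertion (1) follows from [III, (2.2)] and assertion (2) from
[III, (3.2)(1)].

For (3) with $h>1$, the group $G$ contains the stabilizer of $\one$ in $\SL(\Lambda)$, by
[III, (3.2)(2)]. The only nonzero vector of $\Lambda/2\Lambda$ fixed by this stabilizer is
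$\one$. Since $G$ fixes $\theta\neq0$, we have $\theta=\one$. So $G$ lies in the stabilizer
of $\theta$, contains its elements of determinant $1$, and has surjective determinant.
$\square$

\stmt{Corollary (1.2).}
\textit{For $s\geq1$, consider the Igusa cover of $S$ that parametrizes bases of
$H^m(X_f,\Z/p^s)$. It is irreducible in cases \textup{(1)} and \textup{(2)}. It has
exactly $2^h-1$ irreducible components in case \textup{(3)}.}

\pf
The cover is smooth, and its components correspond to the cosets of the image of $G$ in
$\GL_h(\Z/p^s)$. $\square$

\stmt{Remark (1.3).}
We do not determine $G$ for $p=2$ and $r\geq2$. The results of Chapter II hold in that
case. But $\Gamma$ then fixes every cycle modulo $2$ that is invariant under the
permutations of each block. For three quadrics in $\PP^4$ these cycles already form a
plane.

\section*{2. Unit roots and class groups}

We remain in one of the three cases of (1.1). For a power $q$ of $p$, choose $f$ uniformly
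at random among the points of $E(\F_q)$ with $X_f$ smooth. The probability that $f\in S$
tends to $1$ as $q\to\infty$.

For $f\in S(\F_q)$, let $U_f(t)\in\Z_p[t]$ be the unit-root factor of the degree $m$
polynomial in the zeta function of $X_f$. It equals
$\det(1-t\,\mathrm{Frob}_q\mid H^m(X_{f,\overline{\F}_q},\Z_p))$ [Il 1, II, \S5].

\stmt{Corollary (2.1).}
\textit{As $q\to\infty$ through powers of $p$, the Frobenius classes become equidistributed
in $G$ for the Haar measure. In particular, for every $s$, the law of $U_f(t)$ modulo
$p^s$ tends to that of $\det(1-tg)$ modulo $p^s$, with $g$ Haar-distributed in $G$.}

\pf
The open set $S$, the sheaves $\mathcal F_s$ and, in case (3), the class $\theta$ are
defined over $\F_p$. By (1.1), the arithmetic and geometric monodromy groups therefore
coincide. Apply the Chebotarev theorem over finite fields [K-S, 9.7] to the finite
quotients of $G$. $\square$

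\medskip
For a finite abelian $p$-group $A$, let $\mu_h(A)$ be the Haar measure of the set of
$g\in\GL_h(\Z_p)$ with $\mathrm{Coker}(g-1)\simeq A$. This is the random matrix model of
Friedman and Washington [F-W].

\stmt{Corollary (2.2).}
\textit{Suppose $m=1$, and let $J_f$ be the Jacobian of the curve $X_f$, of genus $h$. As
$q\to\infty$ through powers of $p$, the probability that $J_f(\F_q)[p^\infty]\simeq A$
tends to:}
\begin{enumerate}
\item[(1)] \textit{$\mu_h(A)$, if $p$ is odd, or if $p=2$ and the $X_f$ are plane curves
of even degree;}
\item[(2)] \textit{$(|A/2A|-1)\,\mu_h(A)$, if $p=2$ and the $X_f$ are plane curves of odd
degree.}
\end{enumerate}

\pf
Here $\Lambda_f$ is the $p$-adic Tate module of $J_f(\overline{\F}_q)$. If $g$ denotes
Frobenius on it, then $J_f(\F_q)[p^\infty]\simeq\mathrm{Coker}(g-1)$. The condition
$\mathrm{Coker}(g-1)\simeq A$ is open and closed, so (2.1) gives (1).

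For (2), the $2^h-1$ stabilizers of nonzero vectors modulo $2$ are conjugate, and each has
measure $1/(2^h-1)$. The Haar measure in $G$ of a conjugation-invariant set is therefore
the integral over that set, in $\GL_h(\Z_2)$, of the number of nonzero fixed vectors
modulo $2$. When $\mathrm{Coker}(g-1)\simeq A$, this number is $|A/2A|-1$. $\square$

\end{document}
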